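\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ord}{\mathrm{ord}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmi}{Theorem}
\newtheorem*{cori}{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\title[Bondal's conjecture on projective spaces]{Bott vanishing and Bondal's conjecture on projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

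\begin{document}

\begin{abstract}
Bondal's conjecture predicts that the locus where a Poisson structure on a Fano manifold has rank at most $2k$
has dimension at least $2k+1$. We prove it on projective spaces, in every dimension, for every generic rank and
for every $k$, under a hypothesis that involves only the divisorial part of the first degeneracy locus. The
hypothesis is empty when the rank drops in codimension at least two. The proof applies Bott's vanishing theorem
to bundles of jets, in order to show that the formal Hamiltonian invariants along a hypothetical counterexample
are polynomials.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A vector bundle that is flat along a foliation of codimension $m$ has no characteristic classes of weight larger
than $m$. This is Bott's theorem \cite{bott}. It was refined into a residue formula by Baum and Bott \cite{babo},
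and extended to derived foliations and to positive characteristic by To\"en \cite[\S 4]{toen}. Its main geometric
use is to force singularities: if an ample line bundle is flat along the leaves, the singular set must be large.
The present work concerns a conjecture of Bondal, according to which, for the symplectic foliation of a Poisson
structure, this phenomenon repeats itself at every depth of the singular set.

Let $\pi$ be a Poisson structure on a complex Fano manifold $X$, and let $D_{2k}$ be the locus where its rank is
at most $2k$. Bondal conjectured in 1993 that
$$\dim D_{2k}\geq 2k+1 \qquad\text{whenever } 2k<\dim X$$
(see \cite{bondal}, and also \cite{beau}). His motivation came from the noncommutative deformations of projective
spaces. The bound is far above the dimension expected for a general bivector. It is attained by the
Feigin--Odesskii brackets on even-dimensional projective spaces, whose degeneracy loci are the secant varieties of
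an elliptic normal curve (see \cite{gp}).

The conjecture was proved in dimension three by Polishchuk \cite{pol}, in dimension four by Gualtieri and Pym
\cite{gp}, and in dimension five by Druel, Pereira, Pym and Touzet \cite{dppt}. In higher dimension these works
treat the largest degeneracy loci, and Aza \cite{aza} gives further evidence, concerning half of the loci. Our
theorem treats all the loci at once, for structures of any rank on $\PP^n$.

Let $2\rho$ be the generic rank of $\pi$, and let $\Delta$ be the divisorial part of the zero scheme of
$\pi^\rho$. We call a component of $\Delta$ \emph{logarithmic} if it has multiplicity one and is generically
transverse to the symplectic foliation.

\begin{thmi}[Cor. \ref{cmain}]
Let $\pi$ be a Poisson structure on $\PP^n$. Assume that every component of $\Delta$ of degree at least two is
logarithmic. Then $\dim D_{2k}\geq 2k+1$ for all $k$ with $0\leq 2k<n$.
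\end{thmi}

Nothing is assumed about the corank of $\pi$, the algebraicity of its leaves, its isotropy Lie algebras, or its
singularities in codimension two and more. Hyperplanes may occur in $\Delta$ with any multiplicity. The case
$\Delta=0$ is worth stating separately.

\begin{cori}[Cor. \ref{ccodim}]
Bondal's conjecture holds for every Poisson structure on $\PP^n$ whose rank is constant outside a closed subset of
codimension at least two, and for every limit of such structures.
\end{cori}

We fall short of the full conjecture in two ways. We do not treat other Fano manifolds. On $\PP^n$, we do not
treat the structures for which a non-linear component of $\Delta$ is multiple or tangent to the foliation.
Remark \ref{rlimit} locates the step where both restrictions enter.

Let us describe the argument. One would like to pass from a stratum $Y$ of rank $2r$ to the next one by applying
Bott's theorem to $K_X^{-1}$, an idea that goes back to Bondal and Polishchuk. The difficulty is that $K_X^{-1}$
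need not be flat along the leaves of a deep stratum. The failure is measured by the modular residue of \cite{gp}.
We therefore apply Bott's theorem to other bundles.

If the conjecture fails, there is a minimal stratum $U$ whose boundary is too small. An integration by parts shows
that $K_U$ has no connection (Proposition \ref{pnoconn}). We then construct one, in three steps. First, the
leading terms of the formal Hamiltonian invariants at the points of $U$ form bundles that are flat along the
leaves. In high degree their duals are ample, so they vanish, and the invariants are polynomials (Theorem
\ref{talg}). This is the central point of the paper. Next, minimality makes the formal symmetries of $\pi$
transitive on $U$ (Proposition \ref{ptrans}). Finally, the first step controls the brackets of these symmetries
well enough to correct their Lie derivatives into a connection (Proposition \ref{pconn}).

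Several ingredients are borrowed. Modular vector fields are due to Weinstein \cite{wein}, and their use on
degeneracy loci comes from \cite{pol,gp}. The groupoids of jets in the second step are in the spirit of Gromov's
open-dense orbit theorem \cite{gromov} and of Malgrange's Galois theory \cite{malg}. Theorem \ref{talg} is a
foliated relative of the algebraization theorems of Hironaka and Matsumura \cite{hm}, although its proof is
different. \\

\textbf{Notations and conventions.} We work over $\CC$, and $X=\PP^n$ throughout. Subvarieties, bundles and
connections are algebraic unless stated otherwise. A subbundle is a subsheaf with locally free quotient.
Connections are not required to be flat. The empty set has dimension $-1$.

We fix a non-zero Poisson structure $\pi$ on $X$, of generic rank $2\rho$. We write
$\pi^\sharp(\eta)=\iota_\eta\pi$ and $H_f=\pi^\sharp(df)$, so that $H_f(g)=\{f,g\}$. Powers of $\pi$ are exterior
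powers, and $L_\xi$ is the Lie derivative. For $y\in X$, the completed local ring of $X$ at $y$ is $\hO_y$, with
maximal ideal $\m$.

\section{Preliminaries and recollections}

\subsection{Modular vector fields and invariant subvarieties}

Let $\nu$ be a local generator of $K_X$. The \emph{modular vector field} $v_\nu$ is the derivation defined by
$L_{H_f}\nu=v_\nu(f)\,\nu$. For a unit $u$, the definition gives
\begin{equation}\label{emod}
v_{u\nu}=v_\nu-\pi^\sharp(d\log u).
\end{equation}
Near a point of rank $2\rho$, the coordinate volume form of a Darboux chart has zero modular field. By
\eqref{emod}, $v_\nu$ is therefore Hamiltonian near such a point, in the analytic topology. It follows that a
tensor field on $X$ killed by all local Hamiltonian fields is killed by $v_\nu$. In particular $L_{v_\nu}\pi=0$.

We call \emph{basic fields} the local vector fields $H_f$ and $v_\nu$, and \emph{basic flows} their local
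holomorphic flows. A closed subset of $X$ is \emph{invariant} if its reduced ideal is preserved by the basic
fields. Basic flows preserve invariant subsets. Conversely, suppose that a subset of $X$ is stable, for small
times, under the basic flows. If a function $g$ vanishes on it, then so does $\xi(g)$ for every basic field $\xi$.
Hence its Zariski closure is invariant. In particular the loci $D_{2k}$ are invariant, and so is the singular
locus of an invariant subvariety.

We shall also use Seidenberg's theorem \cite{seid}: in a noetherian $\mathbb{Q}$-algebra, a derivation that
preserves an ideal preserves its minimal primes. Thus the irreducible components of an invariant subset are
invariant. This applies to the components of $\Delta$, which are components of $D_{2\rho-2}$.

\begin{df}\label{dadm}
Let $D$ be a component of $\Delta$, with reduced equation $f$ at its generic point. We say that $D$ is
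\emph{logarithmic} if $\iota_{df}\pi^\rho$ is not divisible by $f^2$. We say that $\pi$ is \emph{admissible} if
every component of $\Delta$ is logarithmic or is a hyperplane.
\end{df}

Write $\pi^\rho=f^aw$, with $w$ not divisible by $f$. Then $w$ spans the determinant of the symplectic foliation
at the generic point of $D$. The component is logarithmic exactly when $a=1$ and $\iota_{df}w\neq0$ on $D$. This is
the condition of the introduction.

\subsection{Bott's vanishing theorem}

Let $U$ be a smooth variety and $\F\subset T_U$ a subbundle of corank $m$. A \emph{connection along $\F$} on a
vector bundle $W$ is a $\CC$-linear map $W\to W\otimes\F^*$ satisfying the Leibniz rule. We need Bott's theorem in
the following form.

\begin{lem}\label{lbott}
Assume that $U$ contains a smooth projective variety $S$ of dimension $m+1$. If $W$ has a connection along $\F$
and $W^*|_S$ is ample, then $W=0$.
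\end{lem}

\textit{Proof.} Suppose $W\neq0$, and let $\mathcal{N}^*\subset\Omega^1_U$ be the annihilator of $\F$. The line
bundle $\det W^*$ has a connection along $\F$, so its class $c\in H^1(U,\Omega^1_U)$ vanishes in $H^1(U,\F^*)$.
Hence $c$ comes from $H^1(U,\mathcal{N}^*)$. As $\wedge^{m+1}\mathcal{N}^*=0$, we get $c^{m+1}=0$. This is absurd,
because $\det W^*$ is ample on $S$. \hfill $\Box$

\subsection{Jets}\label{sjets}

Let $E$ be a vector bundle on a smooth variety $P$. Its jet bundles fit into exact sequences
$$0\to \Sym^k\Omega^1_P\otimes E\to J^kE\to J^{k-1}E\to0.$$
The \emph{Spencer operator} $\sigma:J^{k+1}E\to J^kE\otimes\Omega^1_P$ is characterized by
$\sigma(g\cdot j^{k+1}s)=j^ks\otimes dg$ (see \cite{spencer}). This formula shows that $\sigma$ satisfies the
Leibniz rule relative to the projection $J^{k+1}E\to J^kE$, and that it commutes with the prolongations of
differential operators. For a smooth subvariety $U\subset P$, it induces an operator
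$J^{k+1}E|_U\to J^kE|_U\otimes\Omega^1_U$ with the same two properties.

When $P$ is a projective space and $e\geq0$, we use two further facts.
\begin{enumerate}
\item The Taylor map $H^0(P,\OO(e))\otimes\OO_P\to J^e\OO(e)$ is an isomorphism.
\item For $k>e$, the dual of $\Sym^k\Omega^1_P\otimes\OO(e)$ is ample. Indeed it equals
$\Sym^k(T_P(-1))\otimes\OO(k-e)$, and $T_P(-1)$ is globally generated.
\end{enumerate}

\section{Minimal strata}

\subsection{Definition and first properties}

\begin{df}\label{dmin}
A \emph{minimal stratum with small boundary} is a subset $U=Y\setminus D_{2r-2}$, where $Y\subset X$ is an
irreducible invariant subvariety on which $\pi$ has generic rank $2r\geq2$, such that the following hold.
\begin{enumerate}
\item $\dim(Y\cap D_{2r-2})\leq 2r-2$.
\item The only closed subsets of $U$ stable under the basic flows are $\emptyset$ and $U$.
\end{enumerate}
\end{df}

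\begin{lem}\label{lmin}
If some irreducible invariant subvariety $Y'$ of generic rank $2r\geq2$ satisfies condition $(1)$, then there
exists a minimal stratum with small boundary.
\end{lem}

\textit{Proof.} Choose $Y$ minimal among the irreducible invariant subvarieties of $Y'$ not contained in
$D_{2r-2}$. Condition $(1)$ is inherited. If $C\subset U$ is closed, non-empty and stable under the basic flows,
each component of its closure is invariant and meets $U$. It is therefore equal to $Y$. \hfill $\Box$ \\

Our goal is to show that no such stratum exists when $\pi$ is admissible. \emph{From now until the end of
\S\ref{sconn}, we fix a minimal stratum with small boundary $U\subset Y$.}

By condition $(2)$, $U$ is smooth. The Hamiltonian fields span a subbundle $\F\subset T_U$ of rank $2r$, and
$\pi|_U$ is a nondegenerate section of $\wedge^2\F$. Put $m=\dim U-2r$.

By condition $(1)$, a general linear subspace of codimension $2r-1$ misses $Y\setminus U$. By Bertini's theorem it
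cuts out a smooth connected projective variety
$$S\subset U,\qquad \dim S=m+1.$$
For a general choice we also have $T_yS+\F_y=T_yU$ at some point $y\in S$, since this is a non-empty open
condition on the linear subspace. We fix such an $S$. In particular Lemma \ref{lbott} applies to $(U,\F)$.

\subsection{Equivariant bundles}

The basic flows are germs of automorphisms of $X$ that preserve $\pi$, $U$ and each component of $\Delta$. They
act on the restrictions to $U$ of the bundles of tensors and jets built from these data. We call a morphism
between such bundles \emph{equivariant} if it commutes with these actions, and a subbundle equivariant if it is
preserved by them.

\begin{lem}\label{lequi}
\begin{enumerate}
\item An equivariant morphism of vector bundles on $U$ has constant rank. Its kernel and its image are equivariant
subbundles.
\item Let $(R^k)_k$ be an inverse system of vector bundles on $U$ with equivariant transition maps. For $l$ large,
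the image of $R^l\to R^k$ is a subbundle $\overline R{}^k$ independent of $l$. Its fibre at any $y\in U$ is the
image of $\varprojlim_l R^l_y$ in $R^k_y$.
\end{enumerate}
\end{lem}

\textit{Proof.} The locus where the rank is not maximal is a proper closed subset of $U$, stable under the basic
flows. It is therefore empty, which proves $(1)$. The images in $(2)$ then form a decreasing sequence of
subbundles, which is stationary. The maps $\overline R{}^{k+1}\to\overline R{}^k$ are surjective, and this gives
the last assertion. \hfill $\Box$

\subsection{The canonical class of a minimal stratum}

\begin{prop}\label{pnoconn}
The line bundle $K_U$ has no connection.
\end{prop}

\textit{Proof.} We use the identifications $\wedge^pT_U\simeq\Omega_U^{2r+m-p}\otimes K_U^{-1}$. The polyvector
$\pi^r$ corresponds to a twisted form $\Theta\in H^0(U,\Omega^m_U\otimes K_U^{-1})$, which spans the determinant of
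the conormal bundle of $\F$. By the choice of $S$, the pull-back of $\Theta$ to $S$ is not zero.

Choose local generators $\nu_i$ of $K_X$, with $\nu_j=u_{ij}\nu_i$. The fields $v_{\nu_i}$ are tangent to $U$, and
\eqref{emod} gives
$$r\,(v_{\nu_i}-v_{\nu_j})\wedge\pi^{r-1}=\iota_{d\log u_{ij}}\pi^r .$$
Up to a universal sign, the right-hand side corresponds to $d\log u_{ij}\wedge\Theta$. This cocycle is thus a
coboundary, that is,
\begin{equation}\label{ecup}
c_1(K_X)\cup\Theta=0\quad\text{in } H^1(U,\Omega_U^{m+1}\otimes K_U^{-1}).
\end{equation}

Suppose that $K_U$ has a connection. The first Chern class of $K_U^{-1}|_S$ then vanishes in $H^1(S,\Omega^1_S)$.
By the $\partial\bar\partial$-lemma, this line bundle has a hermitian metric whose Chern connection $\nabla$ is
flat. On a compact K\"ahler manifold, holomorphic forms with flat unitary coefficients are closed, so
$\nabla\Theta=0$ on $S$.

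Let $\kappa$ be the Fubini--Study form, whose class is a non-zero multiple of $c_1(K_X)$. By \eqref{ecup} we have
$\kappa\wedge\Theta=\bar\partial\beta$ on $S$, for a smooth twisted form $\beta$ of type $(m+1,0)$. As
$\dim S=m+1$, we have $\bar\partial\beta=\nabla\beta$. Pairing the coefficients by the metric, we obtain
$$\int_S\kappa\wedge\Theta\wedge\overline\Theta=\int_Sd(\beta\wedge\overline\Theta)=0 .$$
But the first integrand is a non-zero constant times $|\Theta|^2\kappa^{m+1}$. So $\Theta$ vanishes on $S$, a
contradiction. \hfill $\Box$

\section{Formal invariants and formal symmetries}

\subsection{Algebraization of formal invariants}\label{salg}

Write the part of $\Delta$ supported on hyperplanes as $P_1+\dots+P_N$, where each hyperplane is repeated
according to its multiplicity. Put $\Delta_j=P_1+\dots+P_j$, with $\Delta_0=0$. Each $P_j$ is invariant and meets
$S$, so it contains $U$ by minimality. We set $P_0=X$ and
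$$E_0=\wedge^{2\rho+1}T_X,\qquad E_j=\OO_X(\Delta_j)/\OO_X(\Delta_{j-1})\quad(1\leq j\leq N).$$
A reader interested only in the case $\Delta=0$ may take $N=0$ throughout.

Each $E_j$ is a vector bundle on the projective space $P_j$, and is a subbundle of $\OO(e)^{\oplus b}$ for some
$e\geq1$ and some $b$. For $j\geq1$ we simply have $E_j\simeq\OO_{P_j}(j)$. For $j=0$ this follows from the Euler
sequence, which gives $\wedge^pT_X\simeq\Omega_X^{n-p}(n+1)\subset\OO(p+1)^{\oplus b}$.

Vector fields tangent to all the $P_i$, whether holomorphic or formal, act on $E_j$ by Lie derivative. For
$j\geq1$ the action is induced by the derivation of meromorphic functions. We call a section $s$ of $E_j$
\emph{invariant} if $L_{H_f}s=0$ for all local functions $f$ on $X$. The same definition applies to a formal section
at a point $y$. Since $f\mapsto L_{H_f}s$ is a differential operator, it makes no difference whether $f$ is taken
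algebraic, holomorphic or formal. Let $C_j\subset H^0(P_j,E_j)$ be the space of global invariant sections.

\begin{thm}\label{talg}
Let $y\in U$ and $0\leq j\leq N$. Every invariant formal section of $E_j$ at $y$ is the Taylor series of an element
of $C_j$.
\end{thm}

\textit{Proof.} Write $P=P_j$ and $E=E_j\subset\OO(e)^{\oplus b}$. Let $R^k\subset J^kE|_U$ consist of the jets $s$
such that the $(k-1)$-jet of $L_{H_f}s$ vanishes for all $f$. It is the kernel of an equivariant morphism
$$J^kE|_U\longrightarrow \mathcal{H}om\big(J^{k+1}\OO_X|_U,\;J^{k-1}E|_U\big).$$
By Lemma \ref{lequi}, the $k$-jets of invariant formal sections form an equivariant subbundle
$Q^k=\overline R{}^k$ of $J^kE|_U$. The kernel of the surjection $Q^k\to Q^{k-1}$ is an equivariant subbundle
$$W^k\subset(\Sym^k\Omega^1_P\otimes E)|_U .$$

\emph{Step 1: $W^k$ has a connection along $\F$.} The flow of $H_f$ preserves $W^k$. So $L_{H_f}$ acts on the
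sections of $W^k$, and it satisfies the Leibniz rule with respect to $H_f|_U$.

Suppose that $H_f$ vanishes at a point $z\in U$. Then $(L_{H_f}w)(z)$ depends only on $w(z)$, and it is given by
the action of $L_{H_f}$ on $\m^kE/\m^{k+1}E$ at $z$. Now $w(z)$ is the class of an invariant formal section lying
in $\m^kE$. Therefore $(L_{H_f}w)(z)=0$.

It follows that, for any $f$, the vector $(L_{H_f}w)(z)$ depends on $f$ only through $H_f(z)$. Since $\F$ has local
frames made of Hamiltonian fields, the formula $\nabla_{H_f}w=L_{H_f}w$ defines a connection along $\F$.

\emph{Step 2: $W^k=0$ for $k>e$.} The bundle $W^k$ is a subbundle of the restriction of
$(\Sym^k\Omega_P^1\otimes\OO(e))^{\oplus b}$. Its dual is therefore ample on $S$, by \S\ref{sjets}. Step 1 and
Lemma \ref{lbott} give $W^k=0$. Consequently the projections $Q^k\to Q^e$ are isomorphisms for all $k\geq e$. We
denote this bundle by $Q$. Its fibre at any point of $U$ is the space of all invariant formal sections at that
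point.

\emph{Step 3: $Q|_S$ is trivial.} The bundle $R^k$ is the common kernel of the prolongations of the operators
$L_{H_f}$. Hence the Spencer operator sends $R^{k+1}$ into $R^k\otimes\Omega^1_U$. Passing to stable images, it
sends $Q^{k+1}$ into $Q^k\otimes\Omega^1_U$. For $k\geq e$ this is a connection on $Q$, so $\det Q|_S$ is
numerically trivial.

Put $V=H^0(P,\OO(e))^{\oplus b}$. By \S\ref{sjets}, $Q=Q^e$ is a subbundle of $V\otimes\OO_U$. The resulting map
from $S$ to a Grassmannian pulls the Pl\"ucker bundle back to $\det Q^*|_S$, so it is constant. Thus
$Q|_S=V_0\otimes\OO_S$ for a subspace $V_0\subset V$.

\emph{Step 4: conclusion.} For $k\geq e$ there are two morphisms
$$V_0\otimes\OO_S\longrightarrow J^k(\OO(e)^{\oplus b})|_S.$$
One is the Taylor map, and the other is the inclusion of $Q^k|_S\simeq Q|_S$. They agree on $e$-jets. So their
difference takes values in an iterated extension of the bundles $(\Sym^i\Omega^1_P\otimes\OO(e))|_S$, with
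$e<i\leq k$. These bundles have ample duals, hence no non-zero sections, and the two morphisms are equal.

As this holds for all $k$, every invariant formal section at a point of $S$ is the Taylor series of some $s\in V$.
The conditions that $s$ lie in $E$ and be invariant hold formally at one point of $P$, hence everywhere. So
$s\in C_j$, and $\dim C_j\geq\mathrm{rk}\,Q$. At an arbitrary point $y\in U$, the Taylor map $C_j\to Q_y$ is
injective, and it is therefore bijective. \hfill $\Box$

\subsection{Transitivity of formal symmetries}\label{strans}

Put $C=C_0\oplus\dots\oplus C_N$. Let $s\in C_j$. By \eqref{emod}, the local sections $L_{v_\nu}s$ do not depend on
$\nu$, so they glue to a global section. This section is invariant, because $[v_\nu,H_f]=H_{v_\nu(f)}$. The modular
fields thus act through an endomorphism $M$ of $C$ that preserves each $C_j$. It is zero on $C_0$, since the
elements of $C_0$ are tensor fields on $X$.

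Let $G\subset GL(C)$ be the Zariski closure of $\exp(\CC M)$, and let $\g$ be its Lie algebra. The group $G$ is
commutative, preserves each $C_j$, and acts trivially on $C_0$. For every basic flow $\phi$ there is an element
$\gamma\in G$ such that $\phi^*s=\gamma s$ for all $s\in C$.

\begin{df}\label{dsym}
A \emph{formal symmetry} at $y\in U$ is a formal vector field $\xi$ on $X$ at $y$ such that the following hold.
\begin{enumerate}
\item $\xi$ is tangent to $U$ and to $P_1,\dots,P_N$.
\item $L_\xi\pi=0$.
\item There is an element $a(\xi)\in\g$ with $L_\xi s=a(\xi)s$ for all $s\in C$.
\end{enumerate}
We denote by $\s_y$ the Lie algebra of formal symmetries at $y$.
\end{df}

The element $a(\xi)$ is unique, because a global section is determined by its Taylor series. The algebra $\s_y$
contains $H_f$ for every $f\in\hO_y$.

\begin{prop}\label{ptrans}
Let $k\geq1$. The pairs $(j^k\xi,a(\xi))$, for $y\in U$ and $\xi\in\s_y$, form an equivariant subbundle
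$\mathcal{S}^k$ of $J^kT_X|_U\oplus(\g\otimes\OO_U)$, where the basic flows act trivially on $\g$. The evaluation
map $\mathcal{S}^k\to T_U$ is surjective.
\end{prop}

\textit{Proof.} We truncate Definition \ref{dsym}. Let $A^k_y$ be the space of pairs $(\xi,a)$, with $\xi$ a
$k$-jet of vector field at $y$ and $a\in\g$, such that
\begin{itemize}
\item $\xi(I)\subset I+\m^{k+1}$, for $I$ the ideal of $U$ or of one of $P_1,\dots,P_N$;
\item $L_\xi\pi\equiv0$ and $L_\xi s\equiv as$ modulo $\m^k$, for all $s\in C$.
\end{itemize}
The last congruence makes sense. Indeed, if $f_i$ is a local equation of $P_i$, the first condition gives
$\xi(f_i)\equiv u_if_i$ modulo $\m^{k+1}$. The function $u_i$ is determined modulo $\m^k$, because $P_i$ is smooth.

These conditions are linear and depend algebraically on $y$. They are preserved by the basic flows, since $G$ is
commutative. By Lemma \ref{lequi} they define subbundles $A^k$. We have $\varprojlim_kA^k_y=\s_y$, so the same
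lemma gives the first assertion, with $\mathcal{S}^k=\overline A{}^k$. It also reduces the second assertion to the
following claim: for each $k$, the map $A^k\to T_U$ is surjective at some point.

Let $\Gamma$ be the set of pairs $(\phi,\gamma)$ of the following kind. Here $\gamma\in G$, and $\phi$ is the
$k$-jet of an isomorphism of germs $(X,y)\to(X,y')$, with $y,y'\in U$. We require that $\phi$ respect the ideals of
$U$ and of the $P_i$ modulo $\m^{k+1}$, and that
$$\phi^*\pi\equiv\pi,\qquad\phi^*s\equiv\gamma s\qquad\text{modulo }\m^k,\quad\text{for all }s\in C.$$
Then $\Gamma$ is an algebraic variety and a groupoid over $U$. Its orbits are constructible, by Chevalley's
theorem. They are stable under the basic flows, since the jets of these flows belong to $\Gamma$. By minimality
every orbit is dense. Two dense constructible subsets of $U$ meet, so there is only one orbit.

Fix $y_0\in U$, and let $\Gamma_{y_0}$ be the variety of arrows with source $y_0$. The target map
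$\Gamma_{y_0}\to U$ is surjective. By generic smoothness, it is a submersion at some smooth point $\delta$, whose
target we call $y$. Let $u\in T_yU$, and choose a holomorphic arc $\delta_t$ in $\Gamma_{y_0}$, with
$\delta_0=\delta$, whose target has velocity $u$. Then $\delta_t\circ\delta^{-1}$ is an arc of arrows with source
$y$, starting at the identity. Differentiating the equations of $\Gamma$ at $t=0$, we see that its velocity is an
element of $A^k_y$ with value $u$. This proves the claim. \hfill $\Box$

\subsection{Brackets of formal symmetries}

We now assume that $\pi$ is admissible, and we fix $y\in U$. For $\xi\in\s_y$ put
$$\tau(\xi)=\xi\wedge\pi^\rho.$$
This formal section of $E_0$ is the component of $\xi$ transverse to the leaves of maximal dimension.

\begin{lem}\label{ltau}
For $\xi,\xi'\in\s_y$ we have $\tau(\xi)\in C_0$ and $\tau([\xi,\xi'])=0$.
\end{lem}

\textit{Proof.} Contracting the identity $\pi^{\rho+1}=0$ with $dg$ gives $H_g\wedge\pi^\rho=0$ for all $g$. As
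$[\xi,H_f]=H_{\xi(f)}$, the section $\tau(\xi)$ is invariant. It belongs to $C_0$ by Theorem \ref{talg}. Then
$\tau([\xi,\xi'])=L_\xi\tau(\xi')=a(\xi)\tau(\xi')$, and this vanishes because $\g$ acts by zero on $C_0$.
\hfill $\Box$ \\

The bracket of two symplectic vector fields is Hamiltonian. The next lemma is this classical fact, together with a
bound on the poles of the Hamiltonian. We write $\hO_y(\Delta_j)=\hO_y\otimes\OO_X(\Delta_j)$, a submodule of the
fraction field $K$ of $\hO_y$.

\begin{lem}\label{lham}
Let $\xi,\xi'\in\s_y$ satisfy $\tau(\xi)=\tau(\xi')=0$. Then $[\xi,\xi']=H_g$ for some $g\in\hO_y(\Delta_N)$.
\end{lem}

\textit{Proof.} We compute with forms and polyvectors having coefficients in $K$. The polyvector $\pi^\rho$ spans
the determinant of the image of $\pi^\sharp$, so $\xi$ and $\xi'$ lie in this image. Write $\xi'=\pi^\sharp(\eta)$
and put $g=\eta(\xi)\in K$. The Jacobi identity gives
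$$d\eta(H_f,H_{f'})=(L_{\xi'}\pi)(df,df')=0 .$$
Hence $\iota_\xi d\eta$ vanishes on the image of $\pi^\sharp$, which means that it lies in the kernel of
$\pi^\sharp$. Since $L_\xi\pi=0$, we get
$$[\xi,\xi']=\pi^\sharp(L_\xi\eta)=\pi^\sharp(\iota_\xi d\eta+dg)=H_g .$$
To bound the poles of $g$, contract $\xi\wedge\pi^\rho=0$ with $\eta$. This gives
\begin{equation}\label{epole}
g\,\pi^\rho=\rho\;\xi\wedge\xi'\wedge\pi^{\rho-1},
\end{equation}
and the right-hand side has coefficients in $\hO_y$.

The ring $\hO_y$ is factorial, so it is enough to consider a prime $\mathfrak q$ of height one. Completion is flat
and preserves the reducedness of $\Delta_{\mathrm{red}}$. There are therefore two possibilities. Either
$\ord_{\mathfrak q}\pi^\rho=0$, and then \eqref{epole} shows that $\ord_{\mathfrak q}g\geq0$. Or $\mathfrak q$ lies
over the generic point of a component $D=\{f=0\}$ of $\Delta$, with $\ord_{\mathfrak q}f=1$. In that case
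\eqref{epole} bounds the order of the pole of $g$ by the multiplicity of $D$ in $\Delta$. This is what we need if
$D$ is a hyperplane.

Suppose that $D$ is not a hyperplane, so that it is logarithmic. The fields $\xi$ and $\xi'$ preserve the ideal of
the coefficients of $\pi^\rho$. By Seidenberg's theorem they preserve its minimal prime $\mathfrak q$, so that
$\xi(f)$ and $\xi'(f)$ lie in $\mathfrak q$. Moreover $\iota_{df}\pi$ is divisible by $f$, because $D$ is
invariant. The contraction of the right-hand side of \eqref{epole} with $df$ thus has order at least one at
$\mathfrak q$. But $\iota_{df}\pi^\rho$ has order exactly one, by Definition \ref{dadm}. Hence
$\ord_{\mathfrak q}g\geq0$. \hfill $\Box$ \\

If $\xi\in\s_y$ vanishes at $y$, the Lie derivative along $\xi|_U$ acts on the fibre of $K_U$ at $y$ by a scalar.
We denote it by $\chi(\xi)$.

\begin{prop}\label{ptrace}
If $\xi\in\s_y$ satisfies $\xi(y)=0$, $\tau(\xi)=0$ and $a(\xi)=0$, then $\chi(\xi)=0$.
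\end{prop}

\textit{Proof.} For $0\leq j\leq N$, let $\h_j$ be the space of those $g\in\hO_y(\Delta_j)$ with $H_g\in\s_y$.
Thus $\h_0=\hO_y$.

Let $j\geq1$ and $g\in\h_j$. For every $f\in\hO_y$, the function $H_f(g)=-H_g(f)$ has no pole. So the class of $g$
is an invariant formal section of $E_j$, and it belongs to $C_j$ by Theorem \ref{talg}. As $a(\xi)=0$, this class
is killed by $L_\xi$. In other words $\xi(g)\in\hO_y(\Delta_{j-1})$. Since $H_{\xi(g)}=[\xi,H_g]$ lies in $\s_y$,
we have shown that $\xi(\h_j)\subset\h_{j-1}$.

Together with Lemmas \ref{ltau} and \ref{lham}, this shows that $\mathrm{ad}\,\xi$ maps each of the spaces
$$\s_y,\quad\ker\tau,\quad H(\h_N),\quad H(\h_{N-1}),\quad\dots,\quad H(\h_0)$$
into the next one, where $H(\h_j)=\{H_g: g\in\h_j\}$. Therefore $(\mathrm{ad}\,\xi)^{N+2}(\s_y)\subset H(\hO_y)$.

As $\xi(y)=0$, the operator $\mathrm{ad}\,\xi$ induces an endomorphism $\ell$ of $T_yU$, and
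$\chi(\xi)=-\mathrm{tr}\,\ell$. Evaluation at $y$ maps $\s_y$ onto $T_yU$, by Proposition \ref{ptrans}, and it maps
$H(\hO_y)$ onto $\F_y$. So $\ell$ preserves $\F_y$ and is nilpotent on $T_yU/\F_y$. On $\F_y$ it annihilates the
nondegenerate bivector $\pi(y)$, so it has trace zero there as well. \hfill $\Box$

\section{Degeneracy loci}

\subsection{A connection on the canonical bundle}\label{sconn}

\begin{prop}\label{pconn}
If $\pi$ is admissible, then $K_U$ has a connection.
\end{prop}

\textit{Proof.} Fix $k\geq1$ large enough for $C_0\otimes\OO_U$ to be a subbundle of $J^kE_0|_U$. Put
$B=\g\oplus C_0$. By Lemma \ref{ltau}, the rule $\xi\mapsto(a(\xi),\tau(\xi))$ defines a morphism of vector bundles
$$\Phi:\mathcal{S}^k\longrightarrow B\otimes\OO_U .$$
Let $\mathcal{S}^k_0$ be the kernel of the surjection $\mathcal{S}^k\to T_U$, and consider
$$(\Phi,\chi):\mathcal{S}^k_0\longrightarrow(B\oplus\CC)\otimes\OO_U .$$
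The basic flows act trivially on $\g$ and on $C_0$, and they preserve traces. So this morphism is equivariant for
the trivial action on $B\oplus\CC$. By Lemma \ref{lequi} its image is a subbundle, which defines a morphism from
$U$ to a Grassmannian of $B\oplus\CC$. The fibres of this morphism are closed and stable under the basic flows. By
minimality it is constant, so the image of $(\Phi,\chi)$ is $\Lambda\otimes\OO_U$ for a fixed subspace
$\Lambda\subset B\oplus\CC$.

Proposition \ref{ptrace} says that $\Lambda\cap(0\oplus\CC)=0$. Hence there is a linear form $\lambda$ on $B$ such
that $\chi=\lambda\circ\Phi$ on $\mathcal{S}^k_0$. For a local section $\mu$ of $K_U$, a point $y$ and
$\xi\in\s_y$, consider
$$(L_{\xi|_U}\mu)(y)-\lambda(\Phi(\xi))\,\mu(y).$$
For fixed $\mu$, this expression defines an $\OO_U$-linear map $\mathcal{S}^k\to K_U$. It vanishes on
$\mathcal{S}^k_0$, by the choice of $\lambda$. It therefore factors through a map $\nabla\mu:T_U\to K_U$. The
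Leibniz rule for $\nabla$ follows from the one for the Lie derivative. \hfill $\Box$

\subsection{Bondal's inequalities}

We can now prove the main theorem. It is more precise than Bondal's conjecture, since it applies inside every
invariant subvariety.

\begin{thm}\label{tmain}
Let $\pi$ be an admissible Poisson structure on $\PP^n$. Let $Y\subset\PP^n$ be an irreducible invariant subvariety
on which $\pi$ has generic rank $2r$. Then
$$\dim(Y\cap D_{2k})\geq2k+1\qquad\text{for all }0\leq k<r.$$
\end{thm}

\textit{Proof.} By Propositions \ref{pnoconn} and \ref{pconn}, there is no minimal stratum with small boundary.

We argue by induction on $r$, the case $r=0$ being empty. Let $r\geq1$. By Lemma \ref{lmin}, $Y\cap D_{2r-2}$ has
an irreducible component $Y'$ of dimension at least $2r-1$. This component is invariant, and has generic rank
$2r'$ with $r'<r$. If $r'\leq k<r$, then $Y'\subset Y\cap D_{2k}$ and $\dim Y'\geq2k+1$. If $k<r'$, we apply the
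induction hypothesis to $Y'$. \hfill $\Box$

\begin{cor}\label{cmain}
Let $\pi$ be an admissible Poisson structure on $\PP^n$. Then $\dim D_{2k}\geq2k+1$ whenever $0\leq2k<n$.
\end{cor}

\textit{Proof.} For $k<\rho$, take $Y=\PP^n$ in Theorem \ref{tmain}. For $k\geq\rho$ we have $D_{2k}=\PP^n$.
\hfill $\Box$

\begin{cor}\label{ccodim}
The inequalities of Corollary \ref{cmain} hold for every Poisson structure in the Zariski closure of the set of
admissible ones. In particular they hold when the rank of $\pi$ is constant outside a closed subset of codimension
at least two, and for all limits of such structures.
\end{cor}

\textit{Proof.} The loci $D_{2k}$ are the fibres of a projective morphism to the vector space
$H^0(\PP^n,\wedge^2T_{\PP^n})$. Their dimension is therefore upper semicontinuous. If the rank is constant in
codimension one, then $\Delta=0$ and $\pi$ is admissible. \hfill $\Box$

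\begin{rmk}\label{rlimit}
Both limitations of our result come from Theorem \ref{talg}, whose proof rests on the two properties of the jets
of a projective space recalled in \S\ref{sjets}. We used it on $X$ to control the symmetries transverse to the
leaves of maximal dimension. We used it on the non-logarithmic components of $\Delta$ to control the poles of
Hamiltonians. Removing the admissibility hypothesis by this method would require the same algebraization statement
on an arbitrary invariant hypersurface of $\PP^n$. We have not been able to prove it.
\end{rmk}

\end{document}
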